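\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\holo}{\mathcal{O}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\title[Holomorphic rigidity of log Calabi--Yau surfaces]{Holomorphic rigidity of affine log~Calabi--Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
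Biholomorphic affine log Calabi--Yau surfaces are isomorphic as algebraic varieties, and every biholomorphism between them preserves the logarithmic volume form up to a constant. In particular, every holomorphic automorphism of a Markov-type surface is symplectic or anti-symplectic, which answers a question of Andrist. We classify the Markov-type surfaces up to biholomorphism and show that their holomorphic automorphism groups retract onto the algebraic ones. The main tool is a Koebe theorem for Runge embeddings of the ball, proved by passing a special Lagrangian cycle through the center of the ball.
\end{abstract}

\maketitle

\section{Introduction}

After rescaling, Markov's equation $x^2+y^2+z^2=3xyz$ defines a member of the family of \emph{Markov-type surfaces}
\[
M_{A,B,C,D}=\{(x,y,z)\in\CC^3 : x^2+y^2+z^2+xyz=Ax+By+Cz+D\}.
\]
Their regular parts carry the symplectic form $dx\wedge dy/(2z+xy-C)$. By a theorem of El-Huti \cite{ElH}, see also \cite[Section 3]{CL}, the algebraic automorphism group is generated by finitely many linear maps and three \emph{Vieta involutions}, such as $(x,y,z)\mapsto(x,y,C-xy-z)$. Andrist \cite{And} discovered that the holomorphic automorphism group is far larger: these surfaces have the symplectic density property. He asked whether all holomorphic automorphisms preserve the symplectic form up to sign, and what the components of the group are \cite[Question 1.10]{And}. For the background of these questions, including their counterparts for $\CC^*\times\CC^*$, see \cite{FK}.

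The underlying problem is how much of an affine variety is determined by its complex analytic structure. For varieties of log general type, biholomorphisms are algebraic, see Sakai \cite{Sak}. In general they are not, and there are biholomorphic affine threefolds that are not isomorphic \cite{DMP}. We settle the problem for the following class of surfaces.

\begin{definition}
An \emph{affine log Calabi--Yau surface} is a normal affine complex surface $M$ whose minimal resolution has the form $X=Y\setminus Z$, where $Y$ is a smooth projective surface and $Z$ is a reduced simple normal crossing divisor with $K_Y+Z\sim0$. We denote by $\omega$ a rational $2$-form on $Y$ with divisor $-Z$.
\end{definition}

The curve $Z$ is either elliptic or a cycle of rational curves. Examples are the Markov-type surfaces, where $Z$ is a triangle, and the complements of plane cubics with at most nodes.

\begin{theorem}\label{thm-main}
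If two affine log Calabi--Yau surfaces are biholomorphic, then they are isomorphic as algebraic varieties.
\end{theorem}

The given biholomorphism is usually transcendental, and nothing is assumed about its growth. Nevertheless it has to respect the volume forms.

\begin{theorem}\label{thm-volume}
Let $F\colon M\to M'$ be a biholomorphism of affine log Calabi--Yau surfaces. Then $F^*\omega'=c\,\omega$ for a constant $c$. If $(M,\omega)=(M',\omega')$, then $c$ is a root of unity, and $c=\pm1$ when $Z$ is a cycle. In particular, every holomorphic automorphism of a Markov-type surface is symplectic or anti-symplectic.
\end{theorem}

\begin{corollary}
Every complete holomorphic vector field on an affine log Calabi--Yau surface is symplectic. No smooth surface of this class has the density property.
\end{corollary}
\begin{proof}
The root of unity $c$ is constant along a flow. Hence the closed Lie algebra generated by the complete fields consists of symplectic fields. If $V$ is a vector field and $h$ is a function with $V(h)\neq0$, then $V$ and $hV$ are not both symplectic.
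\end{proof}

Together with \cite{And}, this shows that the smooth Markov-type surfaces have the volume density property but not the density property.

\begin{corollary}[see Section \ref{sec-main}]\label{cor-cubic}
The complements of two smooth cubics in $\PP^2$ are biholomorphic if and only if the cubics are projectively equivalent.
\end{corollary}

These results rest on an analogue of Koebe's estimate $|f'(0)/f(0)|\le4$ for univalent maps from the disc to $\CC^*$. Let $\BB\subset\CC^2$ be the unit ball. We call a holomorphic map $f\colon\BB\to M_{\mathrm{reg}}$ a \emph{Runge embedding} if $f^*\holo(M)$ is dense in $\holo(\BB)$. Let $T$ be the class of a torus near infinity, as in Section \ref{sec-logCY}.

\begin{theorem}\label{thm-koebe}
There is an absolute constant $c_0$ with the following property. If $f$ is a Runge embedding of $\BB$ into an affine log Calabi--Yau surface and $f^*\omega=a\,dz_1\wedge dz_2$, then
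\[
|a(0)|\le c_0\Big|\int_T\omega\Big|.
\]
In particular, such a surface contains no Runge domain biholomorphic to $\CC^2$.
\end{theorem}

The proof follows the pattern of Gromov's non-squeezing theorem \cite{Gro}: we find a pseudoholomorphic curve of known area through the center of the ball. Our curves are special Lagrangian tori and their degenerations. Fibrations of $Y\setminus Z$ by such tori were proposed by Auroux \cite{Aur}. The closest earlier result is due to Collins, Jacob and Lin \cite{CJL}, who constructed them for the Ricci-flat Tian--Yau metric when $Y$ is a del Pezzo or rational elliptic surface and $Z$ is smooth. We use their idea of spreading tori over the surface after a hyperk\"ahler rotation. However, our K\"ahler form has to be adapted to the ball, so it is not Ricci-flat and the rotated structure need not be integrable. Some restriction on the form is necessary, by an example of Yuan \cite{Yua}. To deduce Theorem \ref{thm-main}, we combine the topology at infinity with the Torelli theorem of Gross, Hacking and Keel \cite{GHK}.

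\bigskip

For the Markov-type surfaces, smooth or singular, we obtain more precise statements.

\begin{theorem}\label{thm-class}
The surfaces $M_{A,B,C,D}$ and $M_{A',B',C',D'}$ are biholomorphic if and only if $D'=D$ and $(A',B',C')$ arises from $(A,B,C)$ by a permutation and an even number of sign changes.
\end{theorem}

\begin{theorem}\label{thm-split}
For every Markov-type surface $M$ there is an open normal subgroup $G\subset\Aut_{\mathrm{hol}}(M)$, consisting of symplectic automorphisms, such that
\[
\Aut_{\mathrm{hol}}(M)=G\rtimes\Aut_{\mathrm{alg}}(M).
\]
Thus distinct algebraic automorphisms lie in distinct connected components of $\Aut_{\mathrm{hol}}(M)$, and there are infinitely many components.
\end{theorem}

Theorem \ref{thm-volume} answers the first part of Andrist's question. Theorem \ref{thm-split} answers the second part only up to the first of the following problems, which we leave open.

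\begin{question}
Is $G$ connected? Do Theorems \ref{thm-main} and \ref{thm-volume} hold in higher dimensions?
\end{question}

Section \ref{sec-logCY} fixes the notation and recalls the periods of a log Calabi--Yau surface. The special Lagrangian cycles are constructed in Section \ref{sec-tori}, and they are used in Section \ref{sec-koebe} to prove Theorems \ref{thm-koebe} and \ref{thm-volume}. Section \ref{sec-main} contains the proof of Theorem \ref{thm-main}, and Section \ref{sec-markov} returns to the Markov-type surfaces.

\section{Log Calabi--Yau Surfaces}\label{sec-logCY}

We use some standard facts, see \cite{Fri,GHK} and \cite[Chapter 8]{Dol}. The surface $Y$ is rational. The compact irreducible curves in $X$ are the exceptional curves of $X\to M$, and they are $(-2)$-curves. Write $Z=Z_1+\dots+Z_k$. Blowing up a node of $Z$ changes neither $X$ nor $\omega$, so we assume $k\geq3$ if $Z$ is a cycle. By Goodman's theorem \cite{Goo}, the complete surface $\overline M=M\cup Z$ carries a very ample effective divisor $P$ with support $Z$. Every regular function on $M$ lies in $H^0(Y,mP)$ for some $m$.

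The part of $Z_1$ on which $Z$ is smooth is $\CC^*$ or $\CC^*/q^{\ZZ}$. In the coordinate $v$ of $\CC^*$, the residue of $\omega$ is a multiple of $dv/v$. Let $\gamma\subset Z_1$ be the circle $|v|=1$.

\begin{lemma}\label{lemma-coord}
After rescaling $\omega$, there are coordinates $(u,v)$ that identify a neighborhood of $\gamma$ with the product of a disc and an annulus, such that
\[
Z=\{u=0\},\qquad \omega=\frac1{(2\pi i)^2}\,\frac{du}u\wedge\frac{dv}v.
\]
\end{lemma}
\begin{proof}
An annulus around $\gamma$ in $Z_1$ is Stein and has trivial normal bundle. The tubular neighborhood theorem \cite[Section 3.3]{For} gives product coordinates. After rescaling, $\omega$ is the stated form times a function $b$ with $b(0,v)=1$. Replace $u$ by $u\exp\int_0^u(b(s,v)-1)\,ds/s$.
\end{proof}

We keep this normalization. Let $T\in H_2(X,\ZZ)$ be the class of the tori $L_r=\{|u|=r,\ |v|=1\}$, oriented so that $\int_T\omega=1$.

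By duality, the homology sequence of $(Y,X)$ with integer coefficients reads
\begin{equation}\label{eq-sequence}
0\to H^1(Z)\to H_2(X)\to\Pic Y\to\ZZ^k\to H_1(X)\to0,
\end{equation}
where $\Pic Y\to\ZZ^k$ is intersection with the $Z_j$. Let $\Lambda$ be the kernel of this map. It is orthogonal to $P$, hence negative definite by the Hodge index theorem. The image $\Gamma$ of $H^1(Z)$ consists of classes that can be pushed out of every compact set. Therefore $\Gamma$ is exactly the radical of the intersection form on $H_2(X)$, and $\Lambda=H_2(X)/\Gamma$. Both are topological invariants of $X$.

If $Z$ is a cycle, then $\Gamma=\ZZ T$. If $Z$ is elliptic, then $\Gamma$ has rank $2$ and $\int_\Gamma\omega$ is a period lattice of $Z$. In both cases $\Pic^0Z\cong\CC/\int_\Gamma\omega$. By the residue theorem, the \emph{period point}
\[
\Lambda\to\Pic^0Z,\qquad \xi\mapsto\xi|_Z,
\]
is given by integrating $\omega$ over a lift of $\xi$ to $H_2(X)$, see \cite[Section 3]{Fri}.

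\section{Special Lagrangian Tori}\label{sec-tori}

Let $s_j$ be the defining section of $\holo(Z_j)$. Choose Hermitian metrics such that $t_j=-\log\|s_j\|^2\geq1$, and such that $t_1=-\log|u|^2$ near $\gamma$. For a K\"ahler form $\theta_Y$ on $Y$ and a small $\varepsilon>0$, put
\[
\theta_*=\theta_Y-\varepsilon\sum_j\ddb\log t_j
=\theta_Y+\varepsilon\sum_j\Big(\frac{i\partial t_j\wedge\bar\partial t_j}{t_j^2}-\frac{\ddb t_j}{t_j}\Big).
\]
The forms $\ddb t_j$ extend smoothly to $Y$. Hence $\theta_*\geq\theta_Y/2$ is a K\"ahler form on $X$, with the usual Poincar\'e growth along $Z$. As $T$ vanishes in $H_2(Y)$, we have $\int_T\theta_*=0$. The symbol $\asymp$ will denote two-sided bounds with uniform constants.

\begin{definition}
A K\"ahler form $\theta$ on $X$ is \emph{admissible} if $\theta\asymp\theta_*$ and $\int_T\theta=0$.
\end{definition}

Write $\omega=\alpha+i\beta$. For admissible $\theta$, let $\kappa>0$ be the function with $(\kappa\theta)^2=\alpha^2$, and let $g$ be the Hermitian metric with fundamental form $\kappa\theta$. Each tangent space has coordinates in which $g$ is Euclidean and $\omega=dz_1\wedge dz_2$. In these coordinates one sees that
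\[
\alpha=g(J\,\cdot\,,\,\cdot\,)
\]
defines an almost complex structure $J$ which induces the complex orientation, and that $\beta+i\kappa\theta$ is a nowhere vanishing $(2,0)$-form for $J$. Consequently:
\begin{itemize}
\item $J$ is compatible with the symplectic form $\alpha$, which does not depend on $\theta$, and the $g$-area of a $J$-holomorphic curve is the integral of $\alpha$;
\item $c_1(X,J)=0$;
\item a real $2$-plane is $J$-invariant if and only if $\theta$ and $\beta$ vanish on it, i.e.\ if and only if it is special Lagrangian.
\end{itemize}

\begin{definition}
A \emph{fiber} for $\theta$ is a cycle $\Sigma=\sum m_j\Sigma_j$ in the class $T$ with connected support, where the $\Sigma_j\subset X$ are distinct compact irreducible $J$-holomorphic curves and the $m_j$ are positive integers. It is \emph{regular} if its support is an embedded torus, and \emph{singular} otherwise.
\end{definition}

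Every fiber has area $1$. This section proves the following statement.

\begin{proposition}\label{prop-fibers}
For every admissible $\theta$, every point of $X$ lies on a fiber.
\end{proposition}

We need three results on pseudoholomorphic curves in $4$-manifolds \cite{Gro,MS,MW}. First, distinct irreducible curves that meet have positive intersection number. Second, since $c_1=0$, an irreducible curve of geometric genus $p$ has self-intersection $2p-2+2\delta$. Here its singularities are topologically those of complex plane curves, and $\delta\geq0$ is the sum of their $\delta$-invariants. Third, let $J_n\to J$ smoothly, all compatible with $\alpha$. Then any sequence of $J_n$-holomorphic maps from tori into a fixed compact set, in a fixed homology class, subconverges to a connected $J$-holomorphic cycle in that class. This is Gromov's compactness theorem.

The first lemma is the usual monotonicity estimate. We include the proof to show that no derivatives of $J$ enter.

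\begin{lemma}\label{lemma-area}
Suppose that $\lambda^{-1}|dx|^2\le g\le\lambda|dx|^2$ on a coordinate ball $B_r=\{x\in\RR^4:|x|<r\}$ in $X$. Then a compact $J$-holomorphic curve through its center has area at least $c(\lambda)r^2$ in $B_r$, where $c(\lambda)>0$.
\end{lemma}
\begin{proof}
Let $A(s)>0$ be the area in $B_s$. For almost all $s$, the curve meets $\partial B_s$ in finitely many loops of total length $\ell(s)\le c_1A'(s)$. Cone off each loop from one of its points. The cones lie in $\overline{B_s}$ and have total area at most $c_2\ell(s)^2$. As $\alpha$ is exact on $B_r$ and bounded with respect to $g$, Stokes' theorem gives $A(s)\le c_3A'(s)^2$. All constants depend only on $\lambda$. Now integrate the resulting lower bound for the derivative of the increasing function $\sqrt A$.
\end{proof}

\begin{lemma}\label{lemma-confine}
The fibers that meet a given compact set lie in a common compact subset of $X$. This subset depends on $\theta$ only through the constants in $\theta\asymp\theta_*$.
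\end{lemma}
\begin{proof}
The function $t=\sum t_j$ exhausts $X$. Cover $Z$ by finitely many charts $(w_1,w_2)$ with $|w_j|<1/3$, in which $Z=\{w_1=0\}$ or $Z=\{w_1w_2=0\}$. Around a point $x\in X$ close to $Z$, use the coordinates $\zeta=(\log w_1,w_2)$ or $\zeta=(\log w_1,\log w_2)$, respectively. They are defined on a ball $B(x)$ of fixed radius, on which $t$ varies by at most a fixed constant $b$. On $B(x)$ we have $|\omega/d\zeta_1\wedge d\zeta_2|\asymp1$, and the metric of $\theta$ is comparable to
\[
\tau_1^{-2}|d\zeta_1|^2+\tau_2^{-2}|d\zeta_2|^2 .
\]
Here $\tau_j=-\log|w_j(x)|$ for a logarithmic coordinate, and $\tau_2=1$ otherwise. Thus
\[
g\asymp\frac{\tau_2}{\tau_1}|d\zeta_1|^2+\frac{\tau_1}{\tau_2}|d\zeta_2|^2 .
\]
Both coefficients are bounded below by a constant times $1/t(x)$. So, for the flat metric on the right, $B(x)$ contains a ball around $x$ of radius comparable to $t(x)^{-1/2}$. By Lemma \ref{lemma-area}, a fiber through $x$ has area at least $c/t(x)$ in $B(x)$.

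Fix a large $n_0$ such that $t<3bn_0$ on the given compact set. A fiber that meets this set and reaches the level $t=3bn_1$ contains points $x_n$ with $t(x_n)=3bn$ for $n_0\le n\le n_1$. The balls $B(x_n)$ are disjoint, whence
\[
1\geq\sum_{n=n_0}^{n_1}\frac c{3bn}.
\]
This bounds $n_1$.
\end{proof}

\begin{lemma}\label{lemma-seed}
Some admissible form has a regular fiber.
\end{lemma}
\begin{proof}
The neighborhood in Lemma \ref{lemma-coord} is Stein and has no second cohomology. After shrinking it, we can therefore write
\[
\theta_*=\ddb\big(\psi(u,v)-\varepsilon\log(-\log|u|^2)\big)
\]
with $\psi$ smooth across $u=0$. Let $\chi$ be a cut-off function on $\RR^2$ with small support that equals $1$ near $0$, and put
\[
\varphi_r=\chi(\log|u/r|,\log|v|)\cdot\big(\psi(u,v)-\psi(0,v)\big).
\]
In the coordinates $(\log u,\log v)$, the $C^2$-norm of $\varphi_r$ is $O(r)$. On its support, the eigenvalues of $\theta_*$ are at least $c|\log r|^{-2}$. Hence $\theta_*-\ddb\varphi_r$ is admissible for small $r$. Near $L_r$ this form is the sum of a $2$-form in $u$ and a $2$-form in $v$, so it vanishes on $L_r$. So does $\beta$, by Lemma \ref{lemma-coord}.
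\end{proof}

The next lemma is McLean's deformation theorem \cite{McL} in our setting.

\begin{lemma}\label{lemma-open}
The union of the regular fibers for $\theta$ is open. If $\theta_s$ is a smooth path of admissible forms, then the set of $s$ for which $\theta_s$ has a regular fiber is open.
\end{lemma}
\begin{proof}
Let $L$ be the support of a regular fiber for $\theta=\theta_{s_0}$. A multiple of $[L]$ equals $T$, so $\int_L\theta_s=\int_L\beta=0$. For a small normal vector field $\xi$ of class $C^{1,1/2}$, consider the embedding $\exp\xi\colon L\to X$ and put
\[
\Psi(s,\xi)=\big((\exp\xi)^*\theta_s,\ (\exp\xi)^*\beta\big).
\]
This is a $C^1$ map into the space of pairs of $C^{0,1/2}$ two-forms with integral zero. Its zeros are pseudoholomorphic tori, which are smooth by elliptic regularity.

We identify $\xi$ with the $1$-form $\eta=(i_\xi\theta)|_L$. Then $(i_\xi\beta)|_L=-\kappa*\eta$, and the derivative of $\Psi$ in $\xi$ at $(s_0,0)$ is
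\[
\eta\mapsto\big(d\eta,\ -d(\kappa*\eta)\big).
\]
The operator $h\mapsto d(\kappa*dh)$ maps functions modulo constants bijectively onto $2$-forms with integral zero. Hence the derivative is surjective, and its kernel is isomorphic to $H^1(L,\RR)=\RR^2$. The implicit function theorem gives the second assertion. For $s=s_0$, it also gives a two-parameter family of tori tangent to the kernel.

A nonzero element of the kernel is locally $dh$ with $d(\kappa*dh)=0$. Its zeros are isolated and have negative index \cite{HW}. Since $L$ is a torus, there are none. So the kernel maps isomorphically onto each normal plane, and the family fills a neighborhood of $L$.
\end{proof}

\begin{lemma}\label{lemma-singular}
For fixed $\theta$, let $R$ be the union of the singular fibers. Then $X\setminus R$ is dense and connected.
\end{lemma}
\begin{proof}
We show that $R$ is a countable union of curves. Its $3$-dimensional Hausdorff measure then vanishes, which implies the assertion.

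Let $\sum m_j\Sigma_j$ be a singular fiber. Since $T\in\Gamma$, we have $T\cdot\Sigma_j=0$ for all $j$. If there are several components, then connectedness gives
\[
m_j\Sigma_j^2=-\sum_{l\neq j}m_l\,\Sigma_l\cdot\Sigma_j<0 .
\]
An irreducible curve of negative square is the only one in its homology class. Hence only countably many such components occur.

If there is one component $\Sigma$, then $\Sigma^2=0$. As it is not an embedded torus, $\Sigma$ is a sphere with one node or one ordinary cusp. Distinct curves of this kind have intersection number zero and are disjoint. Suppose that there are uncountably many. The space $C^0(S^2,X)$ is separable, so one of them, say $\Sigma$, is a uniform limit of others, as a parametrized sphere.

For a node this is impossible, because the transverse intersection of the two branches persists when one of them is perturbed. For a cusp, a regular neighborhood $W$ of $\Sigma$ is a $4$-ball with a $2$-handle attached along a trefoil with framing $0$, just as for a cuspidal fiber of an elliptic surface. Thus $W\setminus\Sigma$ is homotopy equivalent to a torus bundle over the circle, and $\pi_2(W\setminus\Sigma)=0$. So $W\setminus\Sigma$ contains no sphere on which $\alpha$ has positive integral, a contradiction.
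\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-fibers}]
Join the form $\theta_0$ of Lemma \ref{lemma-seed} to $\theta_1=\theta$ by a segment $\theta_s$. These forms are admissible with uniform constants. A regular fiber $mL$ is parametrized by an $m$-fold covering torus of $L$. Lemma \ref{lemma-confine} and Gromov's compactness theorem therefore give:
\begin{itemize}
\item[$(*)$] If $s_n\to s$, $x_n\to x$, and $x_n$ lies on a regular fiber for $\theta_{s_n}$, then $x$ lies on a fiber for $\theta_s$.
\end{itemize}
Let $S\subset[0,1]$ be the set of $s$ for which $\theta_s$ has a regular fiber. It contains $0$ and is open by Lemma \ref{lemma-open}.

For $s\in S$, let $O$ and $R$ be the unions of the regular and of the singular fibers. The set $O\setminus R$ is nonempty and open in $X\setminus R$, and it is closed in $X\setminus R$ by $(*)$. By Lemma \ref{lemma-singular}, it is all of $X\setminus R$. So $O$ is dense in $X$.

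Now let $s\in\overline S$. By this density and $(*)$, every point of $X$ lies on a fiber for $\theta_s$. By Lemma \ref{lemma-singular}, not all of these fibers are singular, so $s\in S$. Hence $S=[0,1]$, and the case $s=1$ is the proposition.
\end{proof}

\section{Runge Embeddings and the Volume Form}\label{sec-koebe}

\begin{proof}[Proof of Theorem \ref{thm-koebe}]
We first construct an admissible form that is almost Euclidean on the ball. This is the only use of the Runge property. Regular functions are dense in $\holo(M)$, so there are regular functions $p_1,p_2$ with $p_j\circ f$ arbitrarily close to $z_j$ on $\frac34\BB$. Choose $m\geq1$ with $p_1,p_2\in H^0(Y,mP)$, and a basis $h_1,\dots,h_n$ of this space. For $\delta>0$ put
\[
\theta=\ddb\log\Big(1+|p_1|^2+|p_2|^2+\delta\sum|h_j|^2\Big)+\delta\,\theta_* .
\]
The first summand is exact on $X$. Since $|mP|$ has no base points, it is the pullback of a Fubini--Study form under a morphism defined on all of $Y$. So it is semipositive and bounded by a multiple of $\theta_Y$. Thus $\theta$ is admissible.

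On $\frac12\overline\BB$, the eigenvalues of $\ddb\log(1+|z|^2)$ relative to $\ddb|z|^2$ lie in $[\frac{16}{25},1]$. For a good approximation and small $\delta$, we therefore have
\[
\tfrac12\,\ddb|z|^2\le f^*\theta\le2\,\ddb|z|^2\quad\text{on }\tfrac12\BB .
\]
The metric $f^*g$ is conformal to $f^*\theta$, and its volume form is $|a|^2$ times the Euclidean one. Hence
\begin{equation}\label{eq-metric}
f^*g\asymp|a|\cdot|dz|^2\quad\text{on }\tfrac12\BB,
\end{equation}
with absolute constants. In particular, $a$ has no zeros there.

As in the proof of Bloch's theorem, let $z_0$ maximize $(\frac12-|z|)^2|a(z)|$ on $\frac12\overline\BB$, and put $r=\frac12(\frac12-|z_0|)$. Then
\[
|a(0)|\le16\,r^2|a(z_0)|,\qquad |a(z)|\le4|a(z_0)|\quad\text{for }|z-z_0|<r .
\]
Apply Harnack's inequality to $\log|4a(z_0)/a|$ on the complex lines through $z_0$. It gives $|a(z)|\geq|a(z_0)|/16$ for $|z-z_0|<r/2$. By \eqref{eq-metric}, Lemma \ref{lemma-area} applies to this ball in the coordinates $|a(z_0)|^{1/2}(z-z_0)$, with an absolute $\lambda$.

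By Proposition \ref{prop-fibers}, a $J$-holomorphic curve of area at most $1$ passes through $f(z_0)$. So $r^2|a(z_0)|$ is bounded by an absolute constant, and so is $|a(0)|$. The last assertion of the theorem follows by restricting an embedding of $\CC^2$ to large balls.
\end{proof}

\begin{remark}
The Runge condition cannot be omitted. By the Riemann--Hilbert correspondence \cite{IIS}, a generic Markov-type surface is biholomorphic to a space of initial conditions of the sixth Painlev\'e equation, which contains $\CC^2$ as an open subset \cite{ST}. That space is algebraic but not affine. So the surfaces in Theorem \ref{thm-main} may well carry further algebraic structures.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm-volume}]
Write $F^*\omega'=h\,\omega$ with $h$ holomorphic on $M_{\mathrm{reg}}$. We claim that $h$ is bounded near each smooth point $x$ of $Z$.

Let $\sigma_0$ be the defining section of $P$. As $P$ is very ample, there are sections $\sigma_1,\sigma_2$ with $\sigma_1(x)=\sigma_2(x)\neq0$ such that $w_2=\sigma_2/\sigma_1$ restricts to a local coordinate on $Z$. Near $x$ we have $\sigma_0/\sigma_1=w_1^m$ for a local equation $w_1$ of $Z$. Then $(w_1,w_2)$ are coordinates around $x=(0,1)$, and
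\[
p_1=\sigma_1/\sigma_0=w_1^{-m},\qquad p_2=\sigma_2/\sigma_0=w_1^{-m}w_2
\]
are regular functions on $M$. Fix a small $\delta>0$. For each point $w\in M$ close to $x$, define
\[
f_w\colon\BB\to M_{\mathrm{reg}},\qquad f_w(z)=\Big(w_1(1+\delta z_1)^{-1/m},\ w_2\,\frac{1+\delta z_2}{1+\delta z_1}\Big).
\]
We have $p_j\circ f_w=p_j(w)(1+\delta z_j)$. So $f_w^*\holo(M)$ contains all polynomials, and both $f_w$ and $F\circ f_w$ are Runge embeddings.

Near $x$ we can write $\omega=b\,w_1^{-1}dw_1\wedge dw_2$ with $b(x)\neq0$. At $z=0$ this gives
\[
(F\circ f_w)^*\omega'=-h(w)\,b(w)\,\frac{\delta^2w_2}m\,dz_1\wedge dz_2 .
\]
Theorem \ref{thm-koebe} for $M'$ bounds this coefficient independently of $w$, which proves the claim.

By Riemann's extension theorems, $h$ extends holomorphically to the compact normal surface $\overline M$. So it is a constant $c$. Finally, $F$ lifts to the minimal resolutions and maps $\Gamma$ onto $\Gamma'$. For an automorphism, multiplication by $c$ thus maps the discrete group $\int_\Gamma\omega\neq0$ onto itself. This group has rank $1$ if $Z$ is a cycle.
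\end{proof}

\section{Proof of the Main Theorem}\label{sec-main}

Let $F\colon M\to M'$ be biholomorphic. We denote its lift $X\to X'$ by the same letter. Since $\Gamma\cong\Gamma'$, the curves $Z$ and $Z'$ are both elliptic or both cycles. By Theorem \ref{thm-volume} and Section \ref{sec-logCY}, $F$ induces an isometry $\mu\colon\Lambda\to\Lambda'$ and an isomorphism of algebraic groups $\iota\colon\Pic^0Z\to\Pic^0Z'$ such that
\begin{equation}\label{eq-periods}
\mu(\xi)|_{Z'}=\iota(\xi|_Z)\quad\text{for all }\xi\in\Lambda .
\end{equation}
The existence of $\iota$ already proves Corollary \ref{cor-cubic}.

Assume for now that $Z$ and $Z'$ are cycles, with their components labelled in cyclic order. This order orients $T$ and identifies $\Pic^0Z$ with $\CC^*$. As $P^2>0$, the Torelli theorem takes the following form.

\begin{theorem}[{\cite[Theorem 1.8 and Remark 1.10]{GHK}}]\label{thm-GHK}
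Suppose that $Z$ and $Z'$ have the same number of components. Consider an isometry $\Pic Y\to\Pic Y'$ that sends $Z_j$ to $Z_j'$ for all $j$ and identifies the positive cones, the sets of $(-2)$-curves in $X$ and $X'$, and the period points. Then it is induced by an isomorphism $(Y,Z)\to(Y',Z')$ of labelled pairs. This isomorphism is unique if $\Pic Y\to\ZZ^k$ is surjective.
\end{theorem}

The map $F$ does not extend to the boundary, so we have to recover the boundary from the topology at infinity. Let $U$ be a closed regular neighborhood of $Z$. Its boundary $N$ is a torus bundle over the circle, see \cite{Neu}. The base is divided into $k$ arcs, one for each $Z_j$. Transporting the meridians of the $Z_j$ around the base gives vectors $e_j$, $j\in\ZZ$, in the fundamental group $\Pi\cong\ZZ^2$ of the torus. Consecutive vectors form a basis, which we declare positive, and
\[
e_{j-1}+Z_j^2\,e_j+e_{j+1}=0,\qquad e_{j+k}=Qe_j,
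\]
where $Q$ is the monodromy. The oriented torus represents $T$. The space $U$ is obtained from $N\times[0,1]$ by collapsing, in $N\times\{1\}$, the circles of direction $e_j$ over the $j$-th arc and the whole tori over the endpoints of the arcs. Blowing up $Z_j\cap Z_{j+1}$ inserts the vector $e_j+e_{j+1}$.

Lift the $e_j$ to points $\tilde e_j$ of the universal cover of $\RR^2\setminus\{0\}$, so that the argument increases by less than $\pi$ at each step. Let $\widetilde Q$ be the lift of $Q$ with $\widetilde Q\tilde e_j=\tilde e_{j+k}$. The group $\widetilde{\mathrm{SL}}_2(\ZZ)$ of all lifts of integral unimodular matrices is the braid group on three strands. Its abelianization $\nu\colon\widetilde{\mathrm{SL}}_2(\ZZ)\to\ZZ$ takes the value $3$ on the quarter turn, and the value $1$ on the lift of $\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$ that has fixed points, cf.\ \cite{PR}.

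\begin{lemma}\label{lemma-fan}
The argument of $\tilde e_j$ tends to $\pm\infty$ as $j\to\pm\infty$. Moreover, $\nu(\widetilde Q)=12-\chi(X)$, where $\chi$ is the Euler characteristic.
\end{lemma}
\begin{proof}
If the arguments are bounded in one direction, they converge to that of a ray fixed by $\widetilde Q$. As $\widetilde Q$ commutes with the half turn, it fixes all rays over the corresponding eigenline of $Q$. So all $e_j$ lie strictly on one side of this line. Let $\ell$ be a linear form that vanishes on it. The ratios $r_j=\ell(e_{j+1})/\ell(e_j)$ are positive and $k$-periodic, and $Z_j^2=-r_j-1/r_{j-1}$. Therefore
\[
\Big(\sum_jx_jZ_j\Big)^2=-\sum_{j\bmod k}\frac{(r_jx_j-x_{j+1})^2}{r_j}\le0
\]
for all real $x_j$. This contradicts $P^2>0$.

In the basis $(e_0,e_1)$, the element $\widetilde Q$ is the product over $j=1,\dots,k$ of the above lifts of
\[
\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}1&-1\\0&1\end{pmatrix}^{Z_j^2}.
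\]
Hence $\nu(\widetilde Q)=\sum(3+Z_j^2)=K_Y^2+k$. By Noether's formula this equals $12-\chi(Y)+k=12-\chi(X)$.
\end{proof}

Suppose that $b_1(X)=0$. By \eqref{eq-sequence}, the classes $Z_j$ are linearly independent. Their span contains $P$, so their intersection matrix is nondegenerate by the Hodge index theorem. This means that $b_1(N)=1$. Hence $\Pi$ is the kernel of $\pi_1(N)\to H_1(N,\RR)$.

The end of $X$ is homeomorphic to $N\times[0,\infty)$, so $F$ induces a homotopy equivalence $N\to N'$ of degree $1$. By the preceding paragraph, this gives an isomorphism
\[
\rho(F)\colon\Pi\to\Pi',
\]
well defined up to powers of the monodromy.

\begin{proposition}\label{prop-algebraize}
Let $Z$ be a cycle and $b_1(X)=0$. After blowing up nodes on both sides, there is an isomorphism $\phi\colon(Y,Z)\to(Y',Z')$ that induces $\mu$ on $\Lambda$ and satisfies $\rho(\phi)=\rho(F)$.
\end{proposition}
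\begin{proof}
\emph{Step 1: matching the boundaries.} Reversing the order of $Z'$ if necessary, we may assume that $N\to N'$ preserves the orientation of the base. As the degree is $1$, the map $\rho=\rho(F)$ then preserves orientation, and $\rho Q\rho^{-1}=Q'$. For a lift $\tilde\rho$, the elements $\tilde\rho\,\widetilde Q\,\tilde\rho^{-1}$ and $\widetilde Q'$ differ by a number of full turns. A full turn has $\nu=12$, and $\chi(X)=\chi(X')$. So they are equal by Lemma \ref{lemma-fan}.

By the same lemma, $(\tilde\rho\,\tilde e_j)$ and $(\tilde e_j')$ define two locally finite unimodular fans on the whole universal cover. Both are invariant under $\widetilde Q'$. Choose an invariant unimodular common refinement. As for toric surfaces, it arises from either fan by repeatedly inserting sums of adjacent vectors, that is, by blowing up nodes. After these blow-ups and a shift of the labels,
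\[
\tilde\rho\,\tilde e_j=\tilde e_j'\quad\text{for all }j,\qquad k=k'.
\]
No blow-up is needed if the two fans already coincide.

\emph{Step 2: extending $\mu$.} There is now a bundle isomorphism $H\colon N\to N'$ that respects the arcs and is affine on the tori, with linear part $\rho$. After translating by a suitable section, it induces the same isomorphism of $\pi_1(N)=\Pi\rtimes\ZZ$ as $F$. It extends to an orientation preserving homeomorphism $H\colon U\to U'$ that maps $Z_j$ onto $Z_j'$ with degree $1$.

We take $U$ so small that $F(U\setminus Z)\subset U'\setminus Z'$. The latter space is aspherical, so $F|_N$ and $H|_N$ are homotopic in it. Inserting this homotopy on a collar of $N$, we glue $F$ on $Y\setminus U$ and $H$ on $U$ to a continuous map $\Phi\colon Y\to Y'$. It has degree $1$, as one sees over a neighborhood of $Z'$. Moreover $b_2(Y)=\chi(X)+k-2=b_2(Y')$. Since the intersection forms are unimodular, $\Phi_*\colon\Pic Y\to\Pic Y'$ is an isometry. It extends $\mu$ and sends $Z_j$ to $Z_j'$.

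\emph{Step 3: applying Theorem \ref{thm-GHK}.} The class $\Phi_*P$ is effective and has positive square, so the positive cones correspond. The $(-2)$-curves correspond because $F$ is biholomorphic. Since $F_*T=H_*T=T'$, Theorem \ref{thm-volume} gives $F^*\omega'=\omega$ for the normalized forms. So the period points agree, and we obtain $\phi$. It maps $Z_j$ to $Z_j'$, hence meridians to meridians, and so $\rho(\phi)=\rho(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Two cases are not covered by Proposition \ref{prop-algebraize}. In both, \eqref{eq-periods} suffices, by classical arguments.

\emph{Case 1: $Z$ is a cycle and $b_1(X)>0$.} After blowing up nodes, $Y$ is a blow-up of a toric surface in $n=\chi(X)$ smooth boundary points, possibly with repetitions \cite[Lemma 1.3]{GHK}. If $n=0$, then $M\cong\CC^*\times\CC^*\cong M'$. In general, $H_1(X)$ is the quotient of $\ZZ^2$ by the meridians of the components that contain a center. So in suitable torus coordinates $(z,w)$, all centers lie on the components $w=0$ and $w=\infty$. The elementary transformations $w\mapsto(z-a)w$ move them all to $w=0$, say to $z=a_1,\dots,a_n\in\CC^*$. Then
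\[
M\cong\{(x,y,z)\in\CC^2\times\CC^*: xy=(z-a_1)\cdots(z-a_n)\}.
\]
The lattice $\Lambda$ is the root lattice $A_{n-1}$ spanned by the differences $E_j-E_l$ of the exceptional classes, and the period point takes the values $a_j/a_l$ on them. The same holds for $M'$. Every isometry of $A_{n-1}$ is a permutation up to sign. By \eqref{eq-periods}, the $a_j'$ therefore arise from the $a_j$ by a permutation and a map $z\mapsto cz^{\pm1}$. Thus $M\cong M'$.

\emph{Case 2: $Z$ is elliptic.} Then $Y$ is a weak del Pezzo surface of degree $d=Z^2$, and $\Lambda=K_Y^\perp$ has rank $9-d$, see \cite[Chapter 8]{Dol}. If $\Lambda=0$, then $Z$ is a plane cubic, and the pair is determined by $\Pic^0Z$.

If $\Lambda=\langle-2\rangle$, then $\overline M$ is a quadric in $\PP^3$. Its rulings, which coincide for a cone, cut out classes $\ell_1,\ell_2$ of degree $2$ on $Z$. They determine the pair: $Z$ is embedded by $\ell_1+\ell_2$, and $\overline M$ is swept out by the lines spanned by the divisors in $|\ell_1|$. Up to translation, they are determined by $\ell_1-\ell_2$, which is the restriction of a generator of $\Lambda$.

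Otherwise $Y$ and $Y'$ are blow-ups of $\PP^2$ in $9-d$ points of a cubic. The discriminant groups of $\Lambda$ and $\Lambda'$ are identified with $\ZZ/d$ by the canonical classes, and $\mu$ acts on them by $\pm1$. For $d\le7$ this holds because $\pm1$ are the only square roots of $1$ modulo $d$, and for $d=8$ because the rank is one. Hence $\mu$ or $-\mu$ extends to an isometry of the Picard groups that preserves the canonical class. In the second case we replace $\iota$ by $-\iota$, and compose $-\mu$ with the longest element of the group generated by the reflections in the $(-2)$-curves. This preserves \eqref{eq-periods}, since these curves do not meet the boundary.

The resulting isometry matches the $(-2)$-curves. It then also matches the $(-1)$-curves, which are the classes $E$ with $E^2=K_Y\cdot E=-1$ that are nonnegative on all $(-2)$-curves. Contracting corresponding curves one at a time, we obtain morphisms of $Y$ and $Y'$ to $\PP^2$ whose line classes $\ell$ and exceptional classes $E_j$ correspond. Each pair is determined by $Z$, $\ell|_Z$ and the points $E_j|_Z$. Choose the isomorphism $Z\to Z'$ that induces $\iota$ and matches the points $E_1|_Z$ and $E_1'|_{Z'}$. As $E_j-E_1$ and $\ell-3E_1$ lie in $\Lambda$, it matches all these data. So $(Y,Z)\cong(Y',Z')$.
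\end{proof}

\section{Markov-type Surfaces}\label{sec-markov}

The closure of $M=M_{A,B,C,D}$ in $\PP^3$ is smooth along the triangle $xyz=0$ at infinity. The singularities of $M$ are rational double points \cite[Section 4]{And}, and $M$ is simply connected \cite[Section 3]{CL}. Thus $M$ is an affine log Calabi--Yau surface with $H_1(X,\ZZ)=0$, $k=3$ and $Z_j^2=-1$. It follows that $e_3=e_2-e_1$ and $Q=-1$. In the bases $(e_1,e_2)$, each biholomorphism of Markov-type surfaces therefore defines an element
\[
\rho(F)\in\mathrm{PGL}_2(\ZZ),
\]
compatibly with composition. This group acts on the Farey tessellation, and $\pm e_1,\pm e_2,\pm e_3$ are the vertices of one of its triangles, which we call $\Delta$.

\begin{lemma}\label{lemma-vieta}
The three Vieta involutions act as the reflections in the sides of $\Delta$. Hence the group that they generate acts simply transitively on the Farey triangles.
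\end{lemma}
\begin{proof}
The pole orders of $(x,y,z)$ along $Z_1,Z_2,Z_3$ are $(0,1,1)$, $(1,0,1)$ and $(1,1,0)$. The involution $z\mapsto C-xy-z$ preserves $Z_1$ and $Z_2$. It exchanges $Z_3$ with the exceptional curve over $Z_1\cap Z_2$, along which the pole orders are $(1,1,2)$. So it fixes $\pm e_1$ and $\pm e_2$, and exchanges $\pm(e_2-e_1)$ with $\pm(e_1+e_2)$. The other two involutions are symmetric to this one. The last assertion is the standard property of the reflection group of an ideal triangle, which is the free product of its three generators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
The stated changes of the coefficients are realized by the same changes of the variables. Conversely, let $F\colon M\to M'$ be biholomorphic. By Lemma \ref{lemma-vieta} we may assume that $\rho(F)$ preserves $\Delta$. Then the two fans in Proposition \ref{prop-algebraize} coincide, so $(Y,Z)\cong(Y',Z')$ without blow-ups.

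The projective cubics are anticanonically embedded. Hence this isomorphism is induced by an affine map of $\CC^3$, which carries one equation to a multiple of the other. The cubic term $xyz$ forces its linear part to be a permutation times a diagonal matrix $\operatorname{diag}(a,b,c)$. The absence of the terms $xy,yz,zx$ forces its translation part to vanish. Comparing coefficients gives $a^2=b^2=c^2=abc$. So $a,b,c\in\{\pm1\}$ and $abc=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}]
Let $G$ be the kernel of the homomorphism
\[
\Aut_{\mathrm{hol}}(M)\to\mathrm{PGL}_2(\ZZ)\times\mathrm O(\Lambda),\qquad F\mapsto(\rho(F),\mu).
\]
Its elements fix $T$, so they are symplectic by Theorem \ref{thm-volume}. Proposition \ref{prop-algebraize} shows that $\Aut_{\mathrm{hol}}(M)=G\cdot\Aut_{\mathrm{alg}}(M)$.

Let $\phi\in G$ be algebraic. By El-Huti's theorem, it is the product of a reduced word in the Vieta involutions and a linear map. The linear map preserves $\Delta$, so the word is empty by Lemma \ref{lemma-vieta}. Thus $\phi$ is an automorphism of $Y$ that preserves each $Z_j$ and acts trivially on $\Lambda$, hence on $\Pic Y$. Since $H_1(X,\ZZ)=0$, the uniqueness in Theorem \ref{thm-GHK} shows that $\phi$ is the identity.

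It remains to see that $G$ is open. Let $F_n$ be automorphisms that converge locally uniformly to the identity. For large $n$ they fix the singular points. By Cartan's Theorem B and the open mapping theorem, they extend to holomorphic self-maps of $\CC^3$ that converge to the identity. The minimal resolution of a rational double point is obtained by successive blow-ups of points, so the lifts to $X$ converge to the identity as well. For large $n$, they are therefore homotopic to the inclusion on a compact set that carries $H_2(X)$, and also on $N$ within the end of $X$. Hence $F_n\in G$.
\end{proof}

\end{document}
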